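# On the Kac–Kazhdan determinant formula for arbitrary Kac–Moody algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the Shapovalov determinant for the Kac–Moody algebra of any generalized Cartan matrix, removing the symmetrizability hypothesis from the theorem of Kac and Kazhdan. The factors attached to an imaginary root are no longer linear. Each is the determinant of a symmetric form, depending linearly on the highest weight, plus an integer multiple of a canonical skew form. This determines the reducible Verma modules and their simple constituents for all highest weights. The new factors have no zeros over the interior of the Tits cone. As a consequence, the Koszul duality of Bezrukavnikov and Yun can be stated in terms of category $\mathcal O$ for every Kac–Moody algebra.

## 0. Introduction

### 0.1. History

Koszul duality was discovered as a property of highest weight modules over semisimple Lie algebras [So], [BGS]. Bezrukavnikov and Yun [BY] proved it for sheaves on the flag variety of any Kac–Moody group. They remarked that, for lack of a localization theorem, their result had no formulation in terms of modules.

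The obstacle lies on the side of modules. If the Cartan matrix is not symmetrizable, there is no Casimir operator, and it has not even been known which Verma modules are reducible.

For symmetrizable matrices this question is answered by the determinant of the contravariant form. It was computed by Shapovalov [Sh] and Jantzen [J] in finite type, and by Kac and Kazhdan [KK] in general. It is a product of linear factors, and the results of Kashiwara–Tanisaki [KT] and Fiebig [F1], [F2] on category $\mathcal O$ rest on it. Recent work on irreducibility of Verma modules, such as [Go], still assumes symmetrizability.

Without that assumption, Kumar and Mathieu found the characters of the maximal integrable highest weight modules by geometric means [Ku], [M], and Neidhardt [N] obtained conditional results towards the Kazhdan–Lusztig conjecture. We know of no earlier formula, even conjectural, for the determinant.

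### 0.2. Main results

Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n$ be the Kac–Moody algebra of an arbitrary generalized Cartan matrix $(A_{ij})_{i,j\in I}$. Let $\dagger$ be the linear anti-involution which fixes $\mathfrak h$ and exchanges $e_i$ and $f_i$. For $\nu\in\mathfrak h^*$ and a positive root $\gamma$, define a symmetric form on $\mathfrak g_{-\gamma}$ by
$$\mathsf B_\nu(u,v)=\nu([u^\dagger,v]).$$
We show in §4.3 that there is a unique family of bilinear forms $\mathsf C$ on the root spaces of $\mathfrak n_-$ such that
$$\mathsf C(f_i,f_i)=0,\qquad \mathsf C([f_i,u],v)=\mathsf C(u,[e_i,v])-\mathsf B_{\alpha_i}(u,[e_i,v]).\tag{0.1}$$
Let $\mathsf J(u,v)=\frac12(\mathsf C(u,v)-\mathsf C(v,u))$ be its skew part. For $k\ge1$ put
$$F_{\gamma,k}(\nu)=\det\big(\mathsf B_{\nu+\rho-k\gamma/2}+k\,\mathsf J\ \big|\ \mathfrak g_{-\gamma}\big).$$
Let $\mathrm{Sh}_\eta(\nu)$ be the contravariant form on the weight space $M(\nu)_{\nu-\eta}=U(\mathfrak n_-)_{-\eta}$ of the Verma module, and let $\mathsf P(\eta)$ be the dimension of this space.

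**Main Theorem.** *For every generalized Cartan matrix and every $\eta$, up to a nonzero constant,*
$$\det \mathrm{Sh}_\eta(\nu)=\prod_{\gamma>0}\ \prod_{k\ge1}F_{\gamma,k}(\nu)^{\mathsf P(\eta-k\gamma)}.$$

If the matrix is symmetrizable, then $\mathsf B_\nu$ is $(\nu,\gamma)$ times a fixed form, and $\mathsf B_{\rho-\gamma/2}$ solves (0.1). Hence $\mathsf J=0$, and we recover the formula of [KK].

### 0.3. A baby case

Take a triangle, with $\gamma=\alpha_1+\alpha_2+\alpha_3$. The space $\mathfrak g_{-\gamma}$ has the basis $u=[f_1,[f_2,f_3]]$, $v=[f_2,[f_1,f_3]]$, and (0.1) gives
$$\mathsf J(u,v)=\tfrac12(A_{12}A_{23}A_{31}-A_{21}A_{32}A_{13}).$$
This is exactly the obstruction to symmetrizability. Suppose $A_{12}=A_{23}=A_{31}=-1$ and the other off-diagonal entries are $-2$. If all $\nu(h_i)$ equal $z$, then $F_{\gamma,1}=49(3z^2+9z+7)$. So the Verma module is reducible at the non-real points $z=(-9\pm\sqrt{-3})/6$.

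### 0.4. Other results

The Main Theorem has the following consequences.

- It gives a sum formula for the Jantzen filtration, a criterion of irreducibility, and the list of simple constituents of every Verma module (Corollary 6.3.1).
- If $\mathrm{Re}(\nu+\rho)$ lies in the interior of the Tits cone, only real roots contribute (Corollary 6.3.2).
- In the block of a dominant integral weight, homomorphisms between projective modules are the extensions between IC-sheaves on the Langlands dual flag variety. By [BY], the projective modules are then equivalent to the tilting sheaves on the flag variety of $\mathfrak g$ (Theorem 7.1.1).

The last equivalence is obtained by comparing Hom spaces. We do not realize it by global sections of $\mathcal D$-modules.

### 0.5. Main steps of the proof

**Step I** (§3). We construct a graded lattice $\mathcal K_\beta(\nu)$ in the Koszul complex of the Bethe equations
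$$\frac{\nu(h_a)}{t_a}-\sum_{j\ne a}\frac{\alpha_j(h_a)}{t_a-t_j}=0 .$$
The link between these equations and singular vectors goes back to [SV] and [FFR]. In our setting they are not the critical point equations of any function, but they remain local on the line with coordinate $t$.

**Step II** (§4). The part of $\mathcal K_\beta$ of degree $0$ computes the Shapovalov determinant. The part of degree $1$ computes $F_{\beta,1}$.

**Step III** (§5). A Lefschetz formula expresses the trace of a $k$-th root of unity on $\mathcal K_{k\gamma}$ in terms of $\mathcal K_\gamma$, by means of the covering $t\mapsto t^k$. Möbius inversion then expresses degree $0$ in terms of degree $1$.

**Step IV** (§6). Step III requires that solutions stay away from $t=0$. This follows from a positivity property of $\mathsf B$, proved in §2.

### 0.6. Organization of the paper

Notation is fixed in §1. The proof of the Main Theorem occupies §§2–6. The application to Koszul duality is in §7.

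## 1. Notation and conventions

### 1.1. Notation concerning Lie algebras

We follow [K]. Thus $\alpha_j(h_i)=A_{ij}$, and no nonzero ideal of $\mathfrak g$ meets $\mathfrak h$ trivially. The realization is defined over $\mathbb Z$, and $\rho$ is real. We put $u^*=\bar u^\dagger$ and $w\cdot\nu=w(\nu+\rho)-\rho$. The simple quotient and the contragredient of $M(\nu)$ are $L(\nu)$ and $M(\nu)^\vee$.

The letter $\beta$ denotes a nonzero element of $Q_+=\sum\mathbb Z_{\ge0}\alpha_i$. We write $k\mid\beta$ if $\beta/k\in Q_+$, and we put
$$F_\beta=\prod_{k\gamma=\beta}F_{\gamma,k},\qquad \nu^{(k)}=\frac{\nu+\rho}{k}-\rho .$$
If $\gamma$ is not a root, then $F_{\gamma,k}=1$. Note that $F_{\gamma,k}(\nu)$ is a nonzero multiple of $F_{\gamma,1}(\nu^{(k)})$.

The Tits cone in $\mathfrak h^*_{\mathbb R}$ is convex, and its interior consists of its points with finite stabilizer. Positive imaginary roots form a $W$-stable set, and their negatives lie in the Tits cone [K, Propositions 3.12 and 5.2].

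A positive root $\gamma$ is *null* if it is $W$-conjugate to an imaginary root of an affine subdiagram. Then $[\mathfrak g_\gamma,\mathfrak g_{-\gamma}]$ is a line $\mathbb Cc_\gamma$, which depends only on the ray of $\gamma$.

### 1.2. Coloured sets

A *coloured set* is a finite set $S$ with a map to $I$. For $a\in S$, the symbols $\alpha_a,h_a,f_a$ refer to the colour of $a$. Put
$$\nu_a=\nu(h_a),\qquad b_{aj}=-\alpha_j(h_a).$$
The *weight* of $S$ is $\sum_a\alpha_a$, and $\mathfrak S$ is its group of colour-preserving permutations.

Given vector spaces $\mathbb M[S]$, functorial for bijections, we put $\mathcal M_\beta=\mathbb M[S]^{\mathfrak S}$ for $S$ of weight $\beta$, and $\mathcal M=\bigoplus\mathcal M_\beta$. Products and brackets defined for disjoint sets induce operations on $\mathcal M$, by summing over all decompositions $S=S'\sqcup S''$. This procedure turns $\bigoplus_\pi\bigotimes_{T\in\pi}\mathbb M[T]$, where $\pi$ runs over the partitions of $S$, into $\mathrm{Sym}\,\mathcal M$.

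### 1.3. Euler characteristics

Let $R=\mathbb C[[\hbar]]$, with valuation $\mathrm{ord}$. For a complex with finite-dimensional homology we put $\chi=\sum(-1)^j\dim H_j$. Traces on complexes are likewise alternating sums. A *very general* point of a variety is one outside a suitable countable union of proper subvarieties.

## 2. Positivity

This section shows that $\mathsf B_\rho$ is positive definite. We let $\mathfrak g$ act through a symmetrizable covering of its diagram, a device related to Webster's unfurling [W]. Coverings of Cartan matrices are also used in [Shi].

### 2.1. Integrable modules

**2.1.1. Lemma.** *For a real dominant integral weight $\Lambda$, the contravariant Hermitian form on $L(\Lambda)$ is positive definite.*

*Proof.* Define a matrix indexed by $I\times\mathbb Q_{>0}$ by
$$\tilde A_{(i,q),(j,r)}=\begin{cases}A_{ij}&\text{if }qA_{ij}=rA_{ji},\\0&\text{otherwise.}\end{cases}$$
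It is a generalized Cartan matrix, symmetrized by $(i,q)\mapsto q$. Every vertex has finitely many neighbours, and $\sum_q\tilde A_{(i,q),(j,r)}=A_{ij}$.

For each finite subdiagram containing $I\times\{1\}$, take the irreducible module with highest weight $\sum_i\Lambda(h_i)\varpi_{(i,1)}$, where $\varpi$ denotes a fundamental weight. These modules are unitary [K, Theorem 11.7], so they embed isometrically in one another. Let $\tilde L$ be their union.

A vector of $\tilde L$ is killed by almost all $e_{(i,q)}$ and $h_{(i,q)}$. By unitarity it is also killed by almost all $f_{(i,q)}$. Hence the operators $\sum_qe_{(i,q)}$ and $\sum_qf_{(i,q)}$ are defined, and they are adjoint to each other. Let $\mathfrak h$ act so that the highest vector has weight $\Lambda$ and $f_{(i,q)}$ has weight $-\alpha_i$. Then $h_i$ acts as $\sum_qh_{(i,q)}$, and the Chevalley relations hold.

The highest vector generates a unitary highest weight module. Such a module is irreducible, so it is $L(\Lambda)$. ∎

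### 2.2. Root spaces

For $0\ne u\in\mathfrak g_{-\gamma}$ put $h_u=[u^*,u]$, so that $\mathsf B_\nu(\bar u,u)=\nu(h_u)$.

**2.2.1. Lemma.**

1. *$h_u$ is a nonzero element of $\sum_{i\in\mathrm{supp}\,\gamma}\mathbb R_{\ge0}h_i$. In particular $\mathsf B_\rho$ is positive definite.*
2. *If $\gamma$ is imaginary and $\xi$ lies in the Tits cone, then $\xi(h_u)\ge0$. The inequality is strict in the interior.*
3. *If $\gamma$ is imaginary and $\gamma(h_u)=0$, then $\gamma$ is null.*

*Proof.* (1) The coefficient of $h_i$ in $h_u$ is $\|uv\|^2$, where $v$ is the highest vector of $L(\varpi_i)$.

Suppose $h_u=0$. Then $\|uw\|=\|u^*w\|$ in every module of Lemma 2.1.1. So $(u^*)^2w=0$ implies $uu^*w=0$, and hence $u^*w=0$. Since $u^*$ is locally nilpotent, it acts by zero. The common annihilator of these modules is an ideal meeting $\mathfrak h$ trivially, so $u=0$.

(2) The standard lifts of simple reflections commute with $*$. Hence $wh_u=h_{u'}$ for some $u'\in\mathfrak g_{-w\gamma}$, and (1) applies to every $wh_u$. So we may assume that $\xi$ is dominant, and then $\xi(h_u)\ge0$. The support $\Theta$ of $h_u$ is not of finite type, since otherwise the longest element of $W_\Theta$ would make $h_u$ negative. This gives the strict inequality.

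(3) We may assume $\gamma(h_i)\le0$ for all $i$. Then $\gamma(h_j)=0$ for $j\in\Theta$. Let $\Theta_0$ be a component of $\Theta$ which is not of finite type, and let $\gamma_0$ be the part of $\gamma$ supported on it. For $j\in\Theta_0$ we have $\gamma_0(h_j)=-(\gamma-\gamma_0)(h_j)\ge0$. By [K, Theorem 4.3], $\Theta_0$ is affine and these numbers vanish. Since $\mathrm{supp}\,\gamma$ is connected, $\gamma=\gamma_0$. ∎

## 3. The Bethe complex

Here we construct the complexes $\mathcal K_\beta(\nu)$, prove a PBW theorem for them, and show that they are local. To each $a\in S$ we attach an even variable $t_a$ and an odd variable $\theta_a$.

### 3.1. Trees

Let $s\in\mathbb C^S$ have distinct coordinates. For a fixed-point-free map $p$ from a subset of $S$ to $S$, put
$$\mathrm{wt}(p)=\prod_c\frac{b_{c,p(c)}}{(t_c-t_{p(c)})(s_c-s_{p(c)})}.$$
Let $X^s_a=X^s_a[S]$ be the sum of $\mathrm{wt}(p)$ over the trees on $S$ with root $a$, where $p$ is the parent map. Put $X^s=\sum_aX^s_a\theta_a$.

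Let $\mathbb L[S]$ be the $\mathbb C$-span of all $X^s$, and $\mathbb E[S]$ the span of all $X_a^s$. For $X=\sum X_a\theta_a\in\mathbb L[S]$ and $T$ disjoint from $S$, put
$$(X\cdot T)=\sum_{a\in S,\,j\in T}\frac{b_{aj}X_a}{t_a-t_j}.$$

**3.1.1. Lemma.** *Let $X\in\mathbb L[S]$ and $Y\in\mathbb L[T]$.*

1. *$\sum_{a\ne j}b_{aj}X_a/(t_a-t_j)=0$, the sum being over $a,j\in S$.*
2. *$[X,Y]:=(X\cdot T)Y-(Y\cdot S)X$ lies in $\mathbb L[S\sqcup T]$.*
3. *For $a\neq a'$ in $S$,*
$$(t_a-t_{a'})X^s[S]=\sum\pm\Big(\sum_{c\in S'',\,j\in S'}\frac{b_{cj}X^s_c[S'']}{s_c-s_j}\Big)X^s[S'].$$
*The sum is over the decompositions $S=S'\sqcup S''$ separating $a$ from $a'$, and the sign is $+$ when $a\in S''$.*
4. *$\mathbb E[S]\cong\mathbb L[S]^*$ as $\mathfrak S$-modules.*

*Proof.* (1) Adding the arrow $a\to j$ to a tree with root $a$ gives a map $p:S\to S$ with exactly one cycle. For $X=X^s$, the coefficient of $\mathrm{wt}(p)$ is the sum of $s_a-s_{p(a)}$ over that cycle, which is zero.

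(2) Add $N$ to the coordinates of $s$ indexed by $S$. As $N\to\infty$, only the trees with a single edge between $S$ and $T$ survive in $NX^s[S\sqcup T]$. The limit is $[X^s[S],X^s[T]]$.

(3) In each tree, write $t_a-t_{a'}$ as a sum over the edges of the path from $a$ to $a'$. Each term cuts the tree in two.

(4) The map $\phi\mapsto(t\mapsto\phi(X^t))$ is injective on $\mathbb L[S]^*$. Its image is $\mathbb E[S]$, because $X^s_a(t)$ is symmetric in $s$ and $t$. ∎

### 3.2. The complex

An *even block* on $T$ is a function $X_a/t_c$, with $X\in\mathbb L[T]$ and $a,c\in T$. An *odd block* on $T$ is an element of $\mathbb L[T]$. Let
$$\mathbb K[S]\subset\mathbb C(t)\otimes\textstyle\bigwedge(\theta)$$
be the $\mathbb C[t]$-span of the products of blocks whose underlying sets partition $S$. The homological degree is the degree in $\theta$. Define a differential $d$ by contracting $\theta_a$ to
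$$\Omega_a=\frac{u_a(t_a)}{t_a}+\sum_{j\ne a}\frac{b_{aj}}{t_a-t_j}.$$
Here $u_a$ is a polynomial which depends only on the colour of $a$. Unless stated otherwise, $u_a$ is the constant $\nu_a$.

**3.2.1. Lemma.** *The differential preserves $\mathbb K[S]$.*

*Proof.* Contract an odd block $X$ on $T$ inside a product. The terms $u_a/t_a$ give polynomial multiples of even blocks. The terms with $j\in T$ cancel by Lemma 3.1.1(1). An even block $Y_e/t_c$ on $T'$ contributes $(X\cdot T')Y_e/t_c=[X,Y]_e/t_c$. For another odd block $Y$, the two mutual terms add up to $[X,Y]$. ∎

We obtain a complex $\mathcal K_\beta(\nu)=\mathbb K[S]^{\mathfrak S}$ of finitely generated modules over $\mathcal A_\beta=\mathbb C[t]^{\mathfrak S}$. This ring is freely generated by the coefficients of the polynomials $y_i(z)=\prod(z-t_a)$, the product being over the $a$ of colour $i$. Its points are coloured divisors on the line.

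We regard $\theta_a$ as $\partial/\partial t_a$, and we tensor every element with $\bigotimes_a dt_a$. Then $d$ is contraction with the form $\sum\Omega_adt_a$. Scaling of $t$ defines a grading $\mathcal K_\beta=\bigoplus_{m\ge0}\mathcal K_{\beta,m}$, in which $t_a$ has degree $1$ and all blocks have degree $0$. Each $\mathcal K_{\beta,m}(\nu)$ is a finite-dimensional subcomplex.

Let $\Phi^l\mathbb K[S]$ be the $\mathbb C[t]$-span of the products of at least $l$ blocks. This is a version of the filtration by diagonals in [FS].

**3.2.2. Lemma.** *We have*
$$\mathrm{gr}_\Phi\,\mathbb K[S]=\bigoplus_\pi\bigotimes_{T\in\pi}\big(\mathbb E[T]\otimes z_T^{-1}\mathbb C[z_T]\ \oplus\ \mathbb L[T]\otimes\mathbb C[z_T]\big),$$
*where $t_a$ acts as $z_T$ for $a\in T$. Hence $\mathrm{gr}_\Phi\,\mathcal K=\mathrm{Sym}(\mathcal E\otimes z^{-1}\mathbb C[z])\otimes\bigwedge(\mathcal L\otimes\mathbb C[z])$.*

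*Proof.* By Lemma 3.1.1(3), multiplication by $t_a-t_{a'}$ splits a block containing $a$ and $a'$. The same identity shows that $X_a/t_c-X_a/t_{c'}$ is a sum of products of two blocks. So the right side surjects onto the left side.

For injectivity, fix $\pi$ and substitute $t_a=z_T+\epsilon t'_a$ for $a\in T\in\pi$. A product of blocks with partition $\pi'$ has a pole in $\epsilon$ of order at most $|S|-|\pi\wedge\pi'|$, where $\wedge$ denotes the common refinement. If $|\pi'|\ge|\pi|$ and $\pi'\ne\pi$, this is less than $|S|-|\pi|$. So on $\Phi^{|\pi|}$ the coefficient of $\epsilon^{|\pi|-|S|}$ recovers the $\pi$-component. ∎

### 3.3. Locality

**3.3.1. Lemma.**

1. *Let $S=S'\sqcup S''$. After inverting all $t_a-t_j$ with $a\in S'$ and $j\in S''$, we have $\mathbb K[S]=\mathbb K[S']\otimes\mathbb K[S'']$.*
2. *Let $t^0\in(\mathbb C^\times)^S$, and suppose that no ratio $t^0_a/t^0_c$ is a $k$-th root of unity other than $1$. Then pull-back under $w_a=t_a^k$ identifies the completions of $\mathbb K[S]$ at $(t^0)^k$ and at $t^0$.*

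*Proof.* Part (1) follows from Lemma 3.1.1(3).

For (2), write
$$\frac{w'(t_c)}{w_c-w_p}=\frac1{t_c-t_p}+\kappa_{cp},$$
where $\kappa_{cp}$ is regular at $t^0$. The pull-back of $X^s$ is given by the defining sum, with each $1/(t_c-t_p)$ replaced by this expression. Expand the products. The $\kappa$-edges cut each tree into subtrees. Fix these edges and the vertex sets $T_l$ of the subtrees, with $T_0$ containing the root, and sum over the rest. The result is a regular function times $X^s[T_0]\prod_{l>0}X^s_{c_l}[T_l]$, where the $c_l$ are the tails of the $\kappa$-edges.

So odd blocks pull back into the completion of $\mathbb K$. Taking coefficients, so do even blocks. The opposite inclusion follows by exchanging $t$ and $w$. ∎

## 4. The two lowest degrees

We now express $\mathcal K_{\beta,0}$ and $\mathcal K_{\beta,1}$ in terms of $\mathfrak g$.

### 4.1. Weight functions

For an ordering $\sigma=(\sigma_1,\dots,\sigma_n)$ of $S$, put
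$$\omega_\sigma(t)=\prod_{l<n}(t_{\sigma_l}-t_{\sigma_{l+1}})^{-1},\qquad \psi_\sigma=\omega_\sigma/t_{\sigma_n},\qquad f_\sigma=f_{\sigma_1}\cdots f_{\sigma_n}.$$
We use two standard facts about partial fractions (cf. [SV]).

- The $\psi_\sigma$ are linearly independent.
- Consider a tree on $S\sqcup\{0\}$ with root $0$, and put $t_0=0$. Then $\prod_c(t_c-t_{p(c)})^{-1}$ is the sum of the $\psi_\sigma$ in which every vertex precedes its parent.

Let $\mathfrak f$ be the free Lie algebra on the $f_i$, and let $\tilde M(\nu)=U(\mathfrak f)v$ be the Verma module for the Chevalley relations alone. Put $\psi_S=\sum\psi_\sigma f_\sigma$ and $\omega_S=\sum\omega_\sigma f_\sigma$. By the second fact, for an ordering $\tau$ of $S\setminus a$,
$$\Omega_a\psi_\tau=\sum_\sigma\Big(\nu_a+\sum_{j\text{ after }a}b_{aj}\Big)\psi_\sigma ,$$
where $\sigma$ runs over the insertions of $a$ into $\tau$. This says that
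$$e_i\,\psi_Sv=\sum_{a\text{ of colour }i}\Omega_a\,\psi_{S\setminus a}v.\tag{4.1}$$

Fix $a_0\in S$. The function $X^s$ of $s$ and the function $\omega_S(s)$ both expand uniquely in the $\omega_\sigma(s)$ with $\sigma_n=a_0$. The coefficients are found by sending $s_{\sigma_1},s_{\sigma_2},\dots$ to infinity in turn, as in Lemma 3.1.1(2). They are
$$[\theta_{\sigma_1},[\theta_{\sigma_2},\dots,\theta_{a_0}]]\quad\text{and}\quad[f_{\sigma_1},[f_{\sigma_2},\dots,f_{a_0}]].\tag{4.2}$$
In particular the values of $\omega_S$ span $\mathfrak f_{-\beta}$.

Identify $\phi\in\tilde M(\nu)^\vee$ with the symmetric function $\phi(\psi_Sv)$. Let $X\in\mathcal L$ act on symmetric functions by
$$X\phi=\sum_{S=T\sqcup T'}\Big(\sum_{a\in T}\frac{\nu_aX_a}{t_a}+(X\cdot T')\Big)\phi(t_{T'}).$$
This action takes the bracket of Lemma 3.1.1(2) to the commutator. It is faithful for $\nu=\rho$, since the translation-invariant function $X_a$ is determined by the residue of $X\cdot1$ at $t_a=0$. So $\mathcal L$ is a Lie algebra.

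By (4.2) there is a surjection $\mathfrak f\to\mathcal L$, $u\mapsto X^u$, which sends $f_a$ to $\theta_a$ and $\omega_S(s)$ to $\sum_{g\in\mathfrak S}X^{gs}$. By (4.1), $X^u$ acts on $\tilde M(\nu)^\vee$ as $u$ does.

**4.1.1. Lemma.** *The map $u\mapsto X^u$ induces $\mathfrak n_-\cong\mathcal L$. The map $\phi\mapsto\phi(\omega_S)$ identifies $\mathfrak g_{-\beta}^*$ with $\mathcal E_\beta$. Moreover*
$$\sum_a\nu_aX^u_a=\mathsf B_\nu(u,\omega_S).\tag{4.3}$$

*Proof.* Applying $u$ to $1$, we see that $\sum\nu_aX_a^u/t_a$ is the contravariant pairing of $uv$ with $\psi_Sv$. So $X^u=0$ if $u$ vanishes in $\mathfrak n_-$. Translate all $t_a$ by $N$, multiply by $N$, and let $N\to\infty$. This gives (4.3).

Since $\mathsf B_\rho$ is nondegenerate, $\mathfrak n_-\to\mathcal L$ is injective, and $\mathcal E_\beta$ contains every $\phi(\omega_S)$. The dimensions agree by Lemma 3.1.1(4). ∎

**4.1.2. Lemma.** *Let $\partial_N$ be the contraction $\theta_a\mapsto t_a^{N-1}$. For $N\geq0$, the homology of $(\mathcal K_\beta,\partial_N)$ is finite-dimensional and lies in homological degree $0$. For $N=0$ it vanishes.*

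*Proof.* By Lemma 3.2.2 and (4.3), the associated graded complex is the Koszul complex of the injection
$$\mathsf B_\rho\otimes z^{N-1}:\ \mathfrak n_-\otimes\mathbb C[z]\to\mathfrak n_-^*\otimes z^{-1}\mathbb C[z].$$
Its homology is the symmetric algebra of the cokernel. ∎

Write $\mathcal K^R_\beta(\nu)$ for the complex $\mathcal K_\beta(\nu+\hbar\rho)$ over $R$. Its differential is $d+\hbar\partial_0$. By Lemma 4.1.2, each graded piece becomes acyclic after inverting $\hbar$. We may therefore define
$$\chi_{\beta,m}(\nu)=\chi\big(\mathcal K^R_{\beta,m}(\nu)\big).$$

### 4.2. Degree zero

**4.2.1. Proposition.** *$\mathcal K_{\beta,0}(\nu)$ is the part of weight $\nu-\beta$ of the Chevalley complex $\bigwedge\mathfrak n_-\otimes M(\nu)^\vee$. Moreover*
$$\mathrm{ord}\det\mathrm{Sh}_\eta(\nu+\hbar\rho)=\sum_\beta\chi_{\beta,0}(\nu)\,\mathsf P(\eta-\beta).\tag{4.4}$$

*Proof.* Let $V\subset\tilde M(\nu)^\vee$ be the part of $\mathcal K$ of degree $0$ and homological degree $0$, including the constant $1$. By Lemma 3.2.2 and the proof of Lemma 3.2.1, the degree $0$ part of $\mathcal K$ is the Chevalley complex $\bigwedge\mathcal L\otimes V$. Also $\dim V_\beta=\mathsf P(\beta)$.

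For very general $\nu$ all $\mathcal K_{\beta,0}(\nu)$ are acyclic, so $V$ is generated by $1$. Then $V\subset M(\nu)^\vee$, and equality follows by counting dimensions. Neither space of functions depends on $\nu$, so they agree for all $\nu$.

Over $R$, the map $M\to M^\vee$ is injective, and its cokernel has length $\mathrm{ord}\det\mathrm{Sh}_\eta$ in depth $\eta$. The Chevalley complex of $M$ is acyclic in every depth $\beta\ne0$. Hence
$$\sum_\beta\chi_{\beta,0}\,e^{-\beta}=\prod_{\gamma>0}(1-e^{-\gamma})^{\dim\mathfrak g_\gamma}\cdot\sum_\eta(\mathrm{ord}\det\mathrm{Sh}_\eta)\,e^{-\eta},$$
which is (4.4). ∎

### 4.3. Degree one

Put $\theta'_a=t_a\theta_a$, and for $X\in\mathbb L[T]$ put $X'=\sum X_a\theta'_a$. By Lemma 3.1.1(3), $X'-t_cX\in\Phi^2\mathbb K[T]$ for $c\in T$. Call the elements of $\mathbb E[T]$ and of $\mathbb L[T]'$ *special blocks*. Lemma 3.2.2 gives
$$\mathbb K[S]_1=\bigoplus_{\emptyset\ne T\subset S}(\mathbb E[T]\oplus\mathbb L[T]')\otimes\mathbb K[S\setminus T]_0.\tag{4.5}$$

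Write an element of degree $1$ in terms of the $\theta'_a$, add $N$ to the $t_a$ with $a\in T$, and let $N\to\infty$. Call the limit $\lim_T$. An ordinary block which meets $T$ is $O(1/N)$. So is a special block which meets both $T$ and its complement. Hence $\lim_T$ is the projection onto the $T$-summand of (4.5).

For $X\in\mathbb L[S]$ we have
$$dX'=\sum_a\nu_aX_a+c(X),\qquad c(X)=\sum_{a\ne j}\frac{b_{aj}\,t_aX_a}{t_a-t_j}.$$
By Lemma 3.1.1(1) this is translation invariant. So it is fixed by $\lim_S$, and lies in $\mathbb E[S]$. By Lemma 4.1.1 we may define a real bilinear form $\mathsf C$ by
$$c(X^u)=\mathsf C(u,\omega_S).$$

**4.3.1. Lemma.** *The forms $\mathsf C$ satisfy (0.1). On $\mathfrak g_{-\gamma}$ we have $\mathsf B_\nu+\mathsf C=\mathsf B_{\nu+\rho-\gamma/2}+\mathsf J$.*

*Proof.* Clearly $c(\theta_a)=0$. For $Y\in\mathbb L[T]$ and $a\notin T$, substitution in the definition gives
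$$c([\theta_a,Y])=(\theta_a\cdot T)\Big(c(Y)+\sum_{j\in T}b_{ja}Y_j\Big).$$
The last sum corresponds to $-\mathsf B_{\alpha_a}$ under (4.3). Translating all variables to infinity in (4.1) gives, for $|S|\geq2$,
$$[e_i,\omega_S]=\sum_{a\text{ of colour }i}\big(\theta_a\cdot(S\setminus a)\big)\,\omega_{S\setminus a}.$$
These two formulas yield (0.1), which clearly determines $\mathsf C$.

As in Lemma 3.1.1(1),
$$c(X^s)=\sum_p\mathrm{wt}(p)\sum_{a\text{ in the cycle}}t_a(s_a-s_{p(a)}).$$
Add the same expression with $s$ and $t$ exchanged. The inner sum becomes $\sum(t_a-t_{p(a)})(s_a-s_{p(a)})$, so the total is
$$\sum_{a\ne j}b_{aj}X^s_a=\sum_a(2\rho-\gamma)(h_a)X^s_a.$$
After summing over $\mathfrak S$, this says that $\mathsf C$ has symmetric part $\mathsf B_{\rho-\gamma/2}$. ∎

**4.3.2. Proposition.** $\chi_{\beta,1}(\nu)=\mathrm{ord}\,F_{\beta,1}(\nu+\hbar\rho)$.

*Proof.* Apply $d$ to a product whose special block is on $T_0$. Since $d\theta'_a=t_a\Omega_a$, all terms stay in the $T_0$-summand, except possibly the cross terms between $T_0$ and an ordinary block. A cross term carries an extra factor $b_{aj}t_a/(t_a-t_j)$, with exactly one of $a,j$ in $T_0$.

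We claim that $\lim_T$ kills the cross terms if $T\not\supset T_0$. The extra factor is bounded unless $a,j\in T$, and some block is $O(1/N)$. If $a,j\in T$, the extra factor is $O(N)$, but both blocks involved are $O(1/N)$. This proves the claim.

For $T=T_0$, the extra factor tends to $b_{aj}$ if $a\in T_0$, and to $0$ otherwise.

So $\mathcal K^R_{\beta,1}(\nu)$ is filtered by the size of the special block. The graded pieces are sums of complexes
$$\big[\mathfrak g_{-\gamma}\otimes R\xrightarrow{\ \mathsf B_{\nu+\hbar\rho-\beta+\gamma}+\mathsf C\ }\mathfrak g_{-\gamma}^*\otimes R\big]\otimes_R\mathcal K^R_{\beta-\gamma,0}(\nu).$$
For $\gamma\ne\beta$, the second factor has finite-dimensional homology and the two terms of the first have equal rank, so $\chi=0$. For $\gamma=\beta$ we apply Lemma 4.3.1. ∎

## 5. Cyclic base change

This section compares the numbers $\chi_{\beta,m}$ for different $m$. Let $n$ be the height of $\beta$, and let $y=\prod_at_a\in\mathcal A_\beta$.

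### 5.1. Periodicity

**5.1.1. Definition.** The pair $(\beta,\nu)$ is *good* if, for every decomposition $\beta=\beta'+\beta''$ with nonzero terms, one of $\mathcal K_{\beta'}(\nu)$ and $\mathcal K_{\beta''}(\nu-\beta')$ is acyclic.

**5.1.2. Proposition.** *Let $(\beta,\nu)$ be good. Then the only homology of $\mathcal K^R_\beta(\nu)$ is $H=H_0$. The map $H\to H[y^{-1}]$ is bijective in all degrees $m\ge0$.*

*Proof.* The homology is finitely generated and killed by a power of $\hbar$. Its support is therefore the support of the homology of $\mathcal K_\beta(\nu)$, which is a cone in $\mathrm{Spec}\,\mathcal A_\beta$.

*The support.* Take a divisor which has weight $\beta'\ne0$ at the point $0$ and weight $\beta''\ne0$ elsewhere. By Lemma 3.3.1(1), the completion of $\mathcal K_\beta$ at this divisor is a completed tensor product of $\mathcal K_{\beta'}$ and $\mathcal K_{\beta''}$. For $t_a$ near $0$ and $t_j$ away from $0$, the mutual terms of the differential are
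$$\frac{b_{aj}\,dt_a}{t_a-t_j}+\frac{b_{ja}\,dt_j}{t_j-t_a}=b_{ja}\frac{dt_j}{t_j}+\cdots,$$
where the dots raise the degree of the first factor. So, for the filtration by that degree, the graded complex is the product of $\mathcal K_{\beta'}(\nu)$ and a completion of $\mathcal K_{\beta''}(\nu-\beta')$. It is acyclic, and the filtration is complete.

Hence the support meets $\{y=0\}$ at most in the origin. In particular it has dimension at most $1$.

*Higher homology.* Put $N=n+1$ and use the polynomials
$$u_i(z)=\nu(h_i)+\hbar+\sum_{0<l<N}x_{il}z^l+z^N,$$
where the $x_{il}$ are $r$ new variables. Filter by the degree $m$. The leading part of the differential is $\partial_N$. By Lemma 4.1.2 the new complex has only zeroth homology $H'$, which is finite and free over $R[x]$. So $H'$ is Cohen–Macaulay of dimension $r+1$ at the closed points of its support with $\hbar=0$.

Now impose the $r$ equations expressing $u_i(z)=\nu(h_i)+\hbar+z^{N-\deg y_i}y_i(z)$. They form a regular sequence on the terms of the complex. Since $y_i(t_a)=0$ for $a$ of colour $i$, the quotient is $\mathcal K^R_\beta(\nu)$. Thus the homology of $\mathcal K^R_\beta(\nu)$ is the Koszul homology of these $r$ elements on $H'$. Its support has dimension at most $1$, so the sequence is locally regular on $H'$, and the higher homology vanishes.

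*Localization.* By Lemma 3.2.2, $\mathbb K[S]$ has a finite filtration whose quotients are polynomial rings in at least one variable, generated in degree $0$. Their local cohomology at the origin lies in negative degrees. The same then holds for the terms of $\mathcal K^R_\beta$, and hence for $H$. By the first step, the local cohomology of $H$ at the origin equals its local cohomology along $y=0$. ∎

For a good pair, $\chi_{\beta,m}(\nu)=\dim H_m$ is thus nonnegative and has period $n$ in $m\ge0$. Let $\bar\chi_\beta(\nu)$ be its mean value.

### 5.2. Traces of roots of unity

We need two forms of the Lefschetz formula. The second is the familiar behaviour of Adams operations on complexes with finite-length homology (cf. [GS]).

**5.2.1. Lemma.** *Let $\mathcal B$ be a power series ring over $\mathbb C$, and let $\mathcal F$ be a perfect complex over $\mathcal B$ with finite-dimensional homology.*

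1. *Let an automorphism $\sigma$ of finite order act on $\mathcal B$ and $\mathcal F$. Let $\bar{\mathcal B}$ be the ring of its fixed locus, and $V$ the conormal space. Then*
$$\mathrm{tr}(\sigma\mid\mathcal F\otimes^L\bar{\mathcal B})=\det(1-\sigma\mid V)\,\mathrm{tr}(\sigma\mid\mathcal F).$$
2. *The cyclic permutation of the $k$-th derived tensor power of $\mathcal F$ over $\mathcal B$ has trace $k^{\dim\mathcal B}\chi(\mathcal F)$.*

*Proof.* For (1), linearize $\sigma$ and use the Koszul resolution of $\bar{\mathcal B}$. For (2), apply (1) to the external power $\mathcal F^{\boxtimes k}$. The cyclic permutation has trace $\chi(\mathcal F)$ on it, and $\prod_{0<l<k}(1-\zeta^l)=k$ for a primitive $k$-th root of unity $\zeta$. ∎

**5.2.2. Proposition.** *Suppose that $(\beta/k,\nu^{(k)})$ is good for all $k\mid\beta$. Let $\zeta$ be an $n$-th root of unity, of order $k$. Then*
$$\frac1n\sum_{m=0}^{n-1}\zeta^m\chi_{\beta,m}(\nu)=\begin{cases}\frac1k\,\bar\chi_{\beta/k}(\nu^{(k)})&\text{if }k\mid\beta,\\0&\text{otherwise.}\end{cases}$$

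*Proof.* By Proposition 5.1.2, the sum is the trace of the rotation $\sigma:t\mapsto\zeta t$ on the derived restriction of $\mathcal K^R_\beta(\nu)$ to the smooth hypersurface $y=1$. This restriction has finite-dimensional homology, and only the $\sigma$-invariant divisors contribute to the trace.

Such divisors exist only if $\beta=k\gamma$ with $\gamma\in Q_+$. They are the preimages, under $w=t^k$, of the divisors $\bar D$ of weight $\gamma$ on a hypersurface $\prod w_a=\pm1$. Fix one of them, and write it as $D=\sum_{l\in\mathbb Z/k}\zeta^lD_0$, where the $k$ summands have disjoint supports. Let $S=\bigsqcup S_l$ be the corresponding decomposition.

By Lemma 3.3.1, the completion of $\mathcal K^R_\beta$ at $D$ is, as a module, the $k$-th external power over $R$ of the completion of $\mathcal K^R_\gamma$ at $\bar D$. The rotation permutes the factors cyclically. This module has two differentials: its own $d$, and the differential $d'$ of the external power of $\mathcal K_\gamma(\nu^{(k)}+\hbar\rho/k)$.

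We compare them using
$$\frac{kt^{k-1}}{t^k-t'^k}=\sum_{r\in\mathbb Z/k}\frac1{t-\zeta^rt'},\qquad\sum_{r\ne0}\frac1{1-\zeta^r}=\frac{k-1}2,\qquad\nu_a-k\nu^{(k)}_a=k-1.$$
We find that $d-d'$ is contraction with $\sum\vartheta_adt_a$, where for $a\in S_l$
$$\vartheta_a=\sum_{r\ne0}\Big(\sum_{j\in S_{l+r}}\frac{b_{aj}}{t_a-t_j}-\sum_{j\in S_l}\frac{b_{aj}}{t_a-\zeta^rt_j}\Big).$$
The last sum includes $j=a$. Since $b_{aa}=-2$, these terms supply exactly $(k-1)/t_a$. This is the source of the shift by $\rho$.

Let $\mathcal V$ be the vector bundle of functions on the universal coloured divisor. A section $\phi$ of $\mathcal V$ defines a contraction with $\sum\phi(t_a)dt_a$, which preserves the completed module. Adding the tautological contraction to $d'$ gives a $\sigma$-equivariant complex on the total space of $\mathcal V$. Our two complexes are its derived pull-backs along the sections $0$ and $\vartheta$.

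The section $\vartheta$ vanishes on the fixed locus of $\sigma$, where the $(l+r)$-th part of the divisor is $\zeta^r$ times the $l$-th part. So the two complexes have equivariantly isomorphic derived restrictions to the fixed locus.

Now restrict further to $y=1$. Let $\mathcal F$ be the derived restriction of $\mathcal K_\gamma(\nu^{(k)}+\hbar\rho/k)$ to the corresponding hypersurface, completed at $\bar D$. Its base ring includes $\hbar$, so it has dimension $n/k$. We have shown that the restriction of our complex to the fixed locus is the $k$-th derived tensor power of $\mathcal F$.

Each nontrivial power of $\zeta$ occurs $n/k$ times in the conormal space. By the two parts of Lemma 5.2.1, the contribution $\tau_D$ of $D$ to the trace satisfies
$$k^{n/k}\,\tau_D=k^{n/k}\chi(\mathcal F).$$
Finally, Proposition 5.1.2 shows that the sum of $\chi(\mathcal F)$ over all $\bar D$ is $\frac nk\bar\chi_\gamma(\nu^{(k)})$. Rescaling $\hbar$ does not change this number. ∎

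**5.2.3. Corollary.** *Under the same hypothesis, $\chi_{\beta,0}(\nu)=\mathrm{ord}\,F_\beta(\nu+\hbar\rho)$. If this number is zero, then $\mathcal K_\beta(\nu)$ is acyclic. If it is positive, then $M(\nu)$ has a singular vector of weight $\nu-\beta$.*

*Proof.* Let $\varphi$ and $\mu$ be the functions of Euler and Möbius. Fourier inversion gives
$$\chi_{\beta,0}(\nu)=\sum_{k\mid\beta}\frac{\varphi(k)}k\bar\chi_{\beta/k}(\nu^{(k)}),\qquad\chi_{\beta,1}(\nu)=\sum_{k\mid\beta}\frac{\mu(k)}k\bar\chi_{\beta/k}(\nu^{(k)}).$$
The same formulas hold for each $(\beta/k,\nu^{(k)})$. Since $\varphi(k)/k=\sum_{e\mid k}\mu(e)/e$, we obtain
$$\chi_{\beta,0}(\nu)=\sum_{k\mid\beta}\chi_{\beta/k,1}(\nu^{(k)}).$$
The first assertion now follows from Proposition 4.3.2.

All the mean values are nonnegative. So $\chi_{\beta,0}=0$ forces $\bar\chi_\beta=0$, that is, $H=0$. If $\chi_{\beta,0}>0$, then $H_0(\mathfrak n_-,M(\nu)^\vee)_{\nu-\beta}\ne0$ by Proposition 4.2.1. This space is dual to the space of singular vectors. ∎

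## 6. The determinant formula

It remains to verify the hypothesis of Corollary 5.2.3 in codimension one. It can fail only on one hyperplane, and only when $\beta$ is null.

### 6.1. Two lemmas

**6.1.1. Lemma.** *Suppose that $F_{\beta'}(\nu)$ and $F_{\beta''}(\nu-\beta')$ both vanish on an irreducible hypersurface $Z$. Then $\beta'$ and $\beta''$ are proportional null roots.*

*Proof.* Let the vanishing factors be $F_{\gamma',k'}$ and $F_{\gamma'',k''}$, and put $\beta=\beta'+\beta''$. The top-degree part of the equation of $Z$ divides $\det\mathsf B_\nu$ on both $\mathfrak g_{-\gamma'}$ and $\mathfrak g_{-\gamma''}$. In particular it is nonzero at $\rho$, so every line parallel to $\rho$ meets $Z$.

The form $\mathsf J$ is real and skew, so $\mathsf J(\bar u,u)$ is imaginary. Hence
$$\mathrm{Re}\,x(h_u)=0\quad\text{whenever } u\ne0\text{ lies in the kernel of }\mathsf B_x+k\mathsf J.\tag{6.1}$$
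Choose $\nu\in Z$ with $\nu+\rho=\beta'/2+z\rho$. Applying (6.1) to $\gamma'$ gives $\mathrm{Re}\,z=0$. Applying it to $\gamma''$ then gives $u''\in\mathfrak g_{-\gamma''}$ with $\beta(h_{u''})=0$. In the same way, the line $\nu+\rho=\beta'+\beta''/2+z\rho$ gives $u'\in\mathfrak g_{-\gamma'}$ with $\beta(h_{u'})=0$.

Suppose that one of the two roots is real, and call it $\alpha$. Then $\alpha^\vee$ divides $\det\mathsf B_\nu$ for the other root. The wall of $\alpha$ meets the interior of the Tits cone, so the other root is also real by Lemma 2.2.1(2). It therefore equals $\alpha$, which contradicts $\beta(h_{u'})=0$.

So both roots are imaginary. By Lemma 2.2.1(2), $\gamma'$ and $\gamma''$ are nonpositive on $h_{u'}$ and $h_{u''}$, so all four values are zero. By Lemma 2.2.1(3) both roots are null. The two determinants are then powers of $c_{\gamma'}$ and $c_{\gamma''}$, so these vectors are proportional.

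We may assume that $\gamma'$ is supported on an affine subdiagram $\Theta$. The support of $\gamma''$ contains that of $c_{\gamma''}$, which is $\Theta$. It contains no vertex outside $\Theta$ adjacent to $\Theta$, because $\gamma''(c_{\gamma'})=0$. Being connected, it equals $\Theta$. ∎

The proof of the next lemma uses complex powers of $f_i$, as in [MFF] and [KT, §2.4].

**6.1.2. Lemma.** *Let $\beta$ be null, and suppose that $\nu(\alpha^\vee)\notin\mathbb Z$ for all real roots $\alpha$. If $M(\nu)$ has a singular vector $u$ of weight $\mu=\nu-\beta$, then $(\nu+\rho)(c_\beta)=0$.*

*Proof.* Let $f=f_i$ and $z=(\nu+\rho)(h_i)$. The space $N=f^zM(\nu)[f^{-1}]$ is a $\mathfrak g$-module by the rule
$$f^{-z}xf^z=\sum_l\binom{-z}l(\mathrm{ad}f)^l(x)f^{-l}.$$
The vectors $f^zv$ and $u'=f^{(\mu+\rho)(h_i)}u$ are singular, of weights $s_i\cdot\nu$ and $s_i\cdot\mu$. The first identifies $N$ with $M(s_i\cdot\nu)[f^{-1}]$.

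On $N/M(s_i\cdot\nu)$ the operator $f$ is locally nilpotent and $h_i$ has no integral eigenvalue. So $e_i$ is injective there, and $u'\in M(s_i\cdot\nu)$.

Repeating this, we may assume that $\beta$ is supported on an affine subdiagram. The Casimir operator of the affine subalgebra then gives the claim. ∎

### 6.2. Proof of the Main Theorem

By inverting the series $\sum\mathsf P(\eta)e^{-\eta}$, define rational functions $D_\beta$ such that
$$\det\mathrm{Sh}_\eta=\prod_\beta D_\beta^{\mathsf P(\eta-\beta)}.$$
By (4.4), $\chi_{\beta,0}(\nu)=\mathrm{ord}\,D_\beta(\nu+\hbar\rho)$. We prove the following statements by induction on the height of $\beta$.

- **(a)** $D_\beta/F_\beta$ is constant.
- **(b)** If $F_\beta$ does not vanish identically on an irreducible hypersurface $Z$, then $\mathcal K_\beta(\nu)$ is acyclic for very general $\nu\in Z$.
- **(c)** If $\beta$ is null, the zero set of $F_\beta$ is $Z_0=\{\nu:(\nu+\rho)(c_\beta)=0\}$.

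Let $Z$ be an irreducible hypersurface, different from $Z_0$ if $\beta$ is null. Let $\nu\in Z$ be very general.

We claim that $(\beta/k,\nu^{(k)})$ is good for all $k\mid\beta$. Otherwise, statement (b) for smaller heights and Lemma 6.1.1 show that $\beta/k$ is a sum of two proportional null roots. So $\beta$ is null. Statement (c) for smaller heights then shows that $\nu^{(k)}\in Z_0$, whence $Z=Z_0$. This proves the claim.

Corollary 5.2.3 now shows that $D_\beta$ and $F_\beta$ have the same order along $Z$, and it proves (b) for $Z$. This completes the induction step if $\beta$ is not null.

Let $\beta$ be null. Then $F_\beta$ is a nonconstant polynomial in $\nu(c_\beta)$. Suppose that it vanishes on a hyperplane $Z\ne Z_0$. By Lemma 2.2.1(2), $c_\beta$ is not proportional to a real coroot. So a very general $\nu\in Z$ is non-integral on all real coroots. Corollary 5.2.3 provides a singular vector, which contradicts Lemma 6.1.2. This proves (c), and with it (b).

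It follows that $D_\beta/F_\beta$ is a constant times a power of $(\nu+\rho)(c_\beta)$. The usual computation of the leading term [Sh], [KK] uses only a PBW basis and the nondegeneracy of $\mathsf B_\rho$. It gives
$$\deg\det\mathrm{Sh}_\eta=\sum_{\gamma,k}\dim\mathfrak g_\gamma\cdot\mathsf P(\eta-k\gamma).$$
So $\deg D_\beta=\sum_{k\gamma=\beta}\dim\mathfrak g_\gamma=\deg F_\beta$, and the power is zero. This proves (a), which is the Main Theorem. ∎

### 6.3. Consequences

**6.3.1. Corollary.** *Let $\nu\in\mathfrak h^*$ be arbitrary.*

1. *The Jantzen filtration in the direction $\rho$ satisfies*
$$\sum_{j>0}\mathrm{ch}\,M(\nu)^j=\sum_\beta\mathrm{ord}\,F_\beta(\nu+\hbar\rho)\cdot\mathrm{ch}\,M(\nu-\beta).$$
2. *$M(\nu)$ is irreducible if and only if no $F_{\gamma,k}$ vanishes at $\nu$.*
3. *$L(\mu)$ is a constituent of $M(\nu)$ if and only if there is a sequence $\nu=\nu_0,\dots,\nu_r=\mu$, with $r\geq0$, such that $\nu_j=\nu_{j-1}-k_j\gamma_j$ and $F_{\gamma_j,k_j}(\nu_{j-1})=0$ for all $j$.*

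*Proof.* We have $\sum_{j>0}\dim M(\nu)^j_{\nu-\eta}=\mathrm{ord}\det\mathrm{Sh}_\eta(\nu+\hbar\rho)$, which gives (1). Since $M(\nu)^1$ is the maximal submodule, (1) shows that its constituents are exactly those of the $M(\nu-\beta)$ with $F_\beta(\nu)=0$. Parts (2) and (3) follow by induction on the height of $\nu-\mu$. ∎

**6.3.2. Corollary.** *Suppose that $\mathrm{Re}(\nu+\rho)$ lies in the interior of the Tits cone. Then $F_{\gamma,k}(\nu)\ne0$ for all imaginary $\gamma$ and all $k$. So every step in Corollary 6.3.1(3) is a reflection $\nu_j=s_\alpha\cdot\nu_{j-1}$ in a real root.*

*Proof.* For imaginary $\gamma$, the weight $\mathrm{Re}(\nu+\rho)-k\gamma/2$ also lies in the interior of the Tits cone. Apply (6.1) and Lemma 2.2.1(2). For a real root $\alpha$, the root space is a line, so $\mathsf J=0$ on it. Then $F_{\alpha,k}$ is a multiple of $(\nu+\rho)(\alpha^\vee)-k$. ∎

## 7. Koszul duality for category $\mathcal O$

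We return to the remark of [BY] recalled in §0.1. We follow Fiebig's method [F2], with Whittaker coinvariants in the role of Soergel's functor, as in [Ba].

### 7.1. Statement

Let $\lambda$ be dominant integral. Let $\mathcal O_\lambda$ consist of the modules in $\mathcal O$ all of whose simple subquotients have the form $L(w\cdot\lambda)$.

Let $G$ and $G^\vee$ be the Langlands dual Kac–Moody groups of our root datum, as in [BY]. Let $\mathcal{IC}_w$ be the IC-sheaves on $U^\vee\backslash G^\vee/B^\vee$, and $\mathcal T_w$ the indecomposable tilting sheaves on $U\backslash G/B$. We forget mixed structures and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$.

**7.1.1. Theorem.** *For every generalized Cartan matrix, $L(w\cdot\lambda)$ has a projective cover $P_w$ in $\mathcal O_\lambda$. There are isomorphisms, compatible with composition,*
$$\mathrm{Hom}(P_x,P_y)\cong\mathrm{Ext}^\bullet(\mathcal{IC}_x,\mathcal{IC}_y)\cong\mathrm{Hom}(\mathcal T_{x^{-1}},\mathcal T_{y^{-1}}).$$

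The second isomorphism is [BY, Theorem 5.3.1], combined with inversion on $G^\vee$. We prove the first.

### 7.2. Proof of Theorem 7.1.1

Let $\hat S$ be the completion of $\mathrm{Sym}\,\mathfrak h$ at $0$, with fraction field $K$. Let $\hat M(\mu)$ be the Verma module over $\hat S$ whose highest weight is $\mu$ plus the inclusion $\mathfrak h\to\hat S$. Put $\Delta_x=\hat M(x\cdot\lambda)$, and let $\mathscr F$ be the category of weight modules with a finite filtration by the $\Delta_x$. Over $K$ all the $\hat M(\mu)$ are simple, and such filtrations split.

*Projective objects.* We claim that $\mathrm{Ext}^1(\hat M(\mu),\Delta_x)=0$ unless $\mu=z\cdot\lambda$ with $z>x$ in the Bruhat order. This group is computed by a finite complex of finite free $\hat S$-modules, so it suffices to check the claim over $\mathbb C$. There it follows from Corollary 6.3.2 and the formula
$$\mathrm{Ext}^1(M(\mu),L(\kappa))=\mathrm{Hom}\big(M(\mu),M(\kappa)^\vee/L(\kappa)\big).$$

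On modules with weights $\le\lambda$, the weight space of weight $y\cdot\lambda$ is represented by a module induced from a truncation of $U(\mathfrak n)$. This module has a finite Verma filtration. By the claim, the Verma modules with highest weight outside $W\cdot\lambda$ can be collected in a submodule. The quotient lies in $\mathscr F$, and it represents the same functor on $\mathscr F$ and on $\mathcal O_\lambda$.

Let $\hat P_y$ be its indecomposable summand which maps onto $\Delta_y$. It lies in $\mathscr F$. On $\mathscr F$, the functor $\mathrm{Hom}(\hat P_y,-)$ is exact, takes free values, and commutes with base change. The module $P_y=\hat P_y\otimes\mathbb C$ is the projective cover of $L(y\cdot\lambda)$.

The multiplicity of $\Delta_x$ in $\hat P_y$ is $[M(x\cdot\lambda):L(y\cdot\lambda)]$, so only $x\le y$ occur. For an upward closed set $\Sigma\subset W$, the claim gives a quotient $\hat P_y^\Sigma$ formed by the $\Delta_x$ with $x\in\Sigma$.

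*The functor $\mathbb V$.* Put $\mathbb VN=N/\sum_i(f_i-1)N$. This is exact on $\mathscr F$, and $\mathbb V\Delta_x=\hat S$. We claim that the natural map
$$\mathbb V\hat P_y\to\mathcal P^x:=\mathrm{Hom}(\hat P_y,\Delta_x)^*\tag{7.1}$$
is surjective. By Nakayama's lemma, it suffices to show that no nonzero submodule of $M(x\cdot\lambda)$ dies in $\mathbb VM(x\cdot\lambda)$.

The module $M(x\cdot\lambda)$ embeds in $M(\lambda)$ by a monomial in the $f_i$. So it suffices to show that every singular weight vector $u\in M(\lambda)$ is a multiple of a monomial applied to $v$. Its weight is some $z\cdot\lambda$. If $z\ne1$, choose $i$ with $(z\cdot\lambda+\rho)(h_i)=-l<0$.

Over the $i$-th copy of $\mathfrak{sl}_2$, the module $M(\lambda)$ is a dominant Verma module tensored with an integrable module. So it is a sum of projectives. Hence $u=f_i^lu'$ with $e_iu'=0$ (cf. [E]). The other $e_j$ kill $u'$, because they commute with the injective operator $f_i$. Induction on the length of $z$ proves the claim.

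*Primes of height one.* Let $D$ be the localization of $\hat S$ at a prime of height one, with residue field $\Bbbk$. If the prime is not generated by a real coroot, then all $\Delta_x\otimes\Bbbk$ are simple by Corollary 6.3.2. In that case $\hat P_y\otimes D$ is a sum of Verma modules.

Suppose the prime is $(\alpha^\vee)$, and let $x<x'=s_\alpha x$. By the Main Theorem and Corollary 6.3.2, $\Delta_{x'}\otimes\Bbbk$ is simple. Moreover the cokernel of $\Delta_x\otimes D\to(\Delta_x\otimes D)^\vee$ has the same length as $\Delta_{x'}\otimes\Bbbk$ in every weight, so it is isomorphic to it.

We obtain an embedding $\iota:\Delta_{x'}\otimes\Bbbk\to\Delta_x\otimes\Bbbk$. We also obtain $\mathrm{Ext}^1(\Delta_{x'}\otimes D,\Delta_x\otimes D)=\Bbbk$, and these are the only extensions between the $\Delta_z\otimes D$. The nonsplit extension is
$$E=\{(a,b)\in(\Delta_x\oplus\Delta_{x'})\otimes D:\ \bar a=\iota(\bar b)\}.$$
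By projectivity, $\hat P_y\otimes D$ is a sum of modules $\Delta_x\otimes D$ and $E$, for various such pairs.

If $E$ occurs, then $\mathbb V\iota\ne0$ by (7.1). After rescaling,
$$\mathbb VE=\{(a,b)\in D^2:\ a\equiv b \bmod\alpha^\vee\}.$$
From these descriptions, a morphism over $K$ between such modules preserves the $D$-lattices if and only if its image under $\mathbb V$ does. A free $\hat S$-module is the intersection of its localizations at primes of height one. Hence
$$\mathrm{Hom}(\hat P_x,\hat P_y)=\{\phi:\mathbb V\hat P_x\to\mathbb V\hat P_y\ \mid\ \phi\otimes K\text{ respects the decompositions indexed by }W\}.\tag{7.2}$$

*Comparison with intersection cohomology.* The moment graph of the Schubert variety of $y$ in $G^\vee/B^\vee$ has vertices $x\le y$. It has an edge with label $\alpha^\vee$ for each pair $x<x'=s_\alpha x$. Put $\mathcal P^x$ on the vertex $x$, and $\mathcal P^{x'}/\alpha^\vee\mathcal P^{x'}$ on the edge. The map from $\mathbb V\hat P_y$ to this edge module factors through $\mathcal P^x$, as one checks over $D$. This defines a sheaf $\mathcal P$ on the graph.

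For upward closed $\Sigma$, the injection $\mathbb V\hat P_y^\Sigma\to\Gamma(\Sigma,\mathcal P)$ is bijective at all primes of height one. Its source is free and its target is torsion-free, so it is bijective. Thus sections over $\Sigma$ extend to global sections. Together with (7.1), this shows that $\mathcal P^x$ and $\Gamma(\{z>x\},\mathcal P)$ have the same image in the modules of the edges going up from $x$. In other words, $\mathcal P$ is pure in the sense of [BM, §1.4].

The canonical sheaf $\mathcal M$ of [BM] is defined by taking projective covers of these images, starting from a stalk of rank one at $y$. Descending induction on the vertices gives maps $\mathcal M\otimes\hat S\to\mathcal P\to\mathcal M\otimes\hat S$ which are the identity at $y$. Their composite is invertible by the minimality of projective covers. Since $\mathcal P$ is indecomposable by (7.2), it equals $\mathcal M\otimes\hat S$.

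By [BM, §1.5], the global sections of $\mathcal M$ form the equivariant intersection cohomology $\mathbb H_y$ of the Schubert variety. So $\mathbb V\hat P_y\cong\hat S\otimes\mathbb H_y$. The bimodule $\mathbb H_y$ is the same for the complex variety and in the setting of [BY]. In both cases it is obtained from the same Bott–Samelson bimodule by cancelling the same summands, which are given by the decomposition theorem.

Over $K$, the decomposition indexed by $W$ is the eigenspace decomposition for the right action of $\mathrm{Sym}\,\mathfrak h$. So (7.2) is the completed space of bimodule maps $\mathbb H_x\to\mathbb H_y$. By [BY, Proposition 3.1.6], these maps are the $B^\vee$-equivariant extensions of IC-sheaves. They form a free $\mathrm{Sym}\,\mathfrak h$-module, whose reduction is $\mathrm{Ext}^\bullet(\mathcal{IC}_x,\mathcal{IC}_y)$ [BY, Lemma 3.1.5 and Corollary B.4.2]. Reducing modulo the maximal ideal of $\hat S$ finishes the proof. ∎

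## References

- [Ba] E. Backelin, *Representation of the category O in Whittaker categories*, Int. Math. Res. Not. (1997).
- [BGS] A. Beilinson, V. Ginzburg, W. Soergel, *Koszul duality patterns in representation theory*, J. Amer. Math. Soc. 9 (1996).
- [BM] T. Braden, R. MacPherson, *From moment graphs to intersection cohomology*, Math. Ann. 321 (2001).
- [BY] R. Bezrukavnikov, Z. Yun, *On Koszul duality for Kac–Moody groups*, Represent. Theory 17 (2013).
- [E] T. Enright, *On the fundamental series of a real semisimple Lie algebra*, Ann. of Math. 110 (1979).
- [F1] P. Fiebig, *The combinatorics of category O over symmetrizable Kac–Moody algebras*, Transform. Groups 11 (2006).
- [F2] P. Fiebig, *Sheaves on moment graphs and a generalization of Verma flags*, Adv. Math. 217 (2008).
- [FFR] B. Feigin, E. Frenkel, N. Reshetikhin, *Gaudin model, Bethe ansatz and critical level*, Comm. Math. Phys. 166 (1994).
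- [FS] B. Feigin, A. Stoyanovsky, *Quasi-particles models for the representations of Lie algebras and geometry of flag manifold*, arXiv:hep-th/9308079.
- [Go] M. Gorelik, *Irreducibility of Verma modules for symmetrizable Kac–Moody superalgebras*, arXiv:2610.06109.
- [GS] H. Gillet, C. Soulé, *Intersection theory using Adams operations*, Invent. Math. 90 (1987).
- [J] J. C. Jantzen, *Kontravariante Formen auf induzierten Darstellungen halbeinfacher Lie-Algebren*, Math. Ann. 226 (1977).
- [K] V. Kac, *Infinite dimensional Lie algebras*, 3rd ed., Cambridge University Press, 1990.
- [KK] V. Kac, D. Kazhdan, *Structure of representations with highest weight of infinite-dimensional Lie algebras*, Adv. Math. 34 (1979).
- [KT] M. Kashiwara, T. Tanisaki, *Kazhdan–Lusztig conjecture for symmetrizable Kac–Moody Lie algebras III*, Asian J. Math. 2 (1998).
- [Ku] S. Kumar, *Kac–Moody groups, their flag varieties and representation theory*, Birkhäuser, 2002.
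- [M] O. Mathieu, *Formules de caractères pour les algèbres de Kac–Moody générales*, Astérisque 159–160 (1988).
- [MFF] F. Malikov, B. Feigin, D. Fuchs, *Singular vectors in Verma modules over Kac–Moody algebras*, Funct. Anal. Appl. 20 (1986).
- [N] W. Neidhardt, *General Kac–Moody algebras and the Kazhdan–Lusztig conjecture*, Pacific J. Math. 159 (1993).
- [Sh] N. Shapovalov, *On a bilinear form on the universal enveloping algebra of a complex semisimple Lie algebra*, Funct. Anal. Appl. 6 (1972).
- [Shi] F. Shi, *Convolution algebras of generalized preprojective algebras and Kac–Moody positive parts*, arXiv:2611.32575.
- [So] W. Soergel, *Kategorie O, perverse Garben und Moduln über den Koinvarianten zur Weylgruppe*, J. Amer. Math. Soc. 3 (1990).
- [SV] V. Schechtman, A. Varchenko, *Arrangements of hyperplanes and Lie algebra homology*, Invent. Math. 106 (1991).
- [W] B. Webster, *Unfurling Khovanov–Lauda–Rouquier algebras*, arXiv:1603.06311.
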